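\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Inv}{\mathcal{I}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\nub}{\bar\nu}
\DeclareMathOperator{\dive}{div}

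\title{Gaussian values force quantum unique ergodicity on curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider high-energy Laplace eigenfunctions on a closed surface whose curvature vanishes nowhere. We prove that every limit of their value distributions which retains the $L^2$ mass has kurtosis at least $3$. Equality forces quantum unique ergodicity, together with Berry's autocorrelation law on most balls at every scale above the wavelength. In particular, on negatively curved surfaces the weakest form of the random wave conjecture, namely convergence in law of the values over the whole surface, implies the conjecture of Rudnick and Sarnak. No $L^p$ bound with $p>2$ is assumed.

As a second application, we show that every isotropic random field on the two-sphere with asymptotically Gaussian frequency components has a consistent empirical power spectrum. This proves one implication of a conjecture of Marinucci and Peccati (2010), and extends it from Gaussian-subordinated fields to all fields of finite variance. In that generality the opposite implication is false.

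\smallskip
\noindent{\bf Keywords}: random wave conjecture; quantum unique ergodicity; isotropic random fields; Young measures; compensated compactness; rectifiability.

\smallskip
\noindent{\bf AMS Classification}: 58J51, 60G60, 35P20, 28A75.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected surface, with area measure $\vol$ normalized to have mass one. Let $\varphi_n$ be real eigenfunctions,
\begin{equation}\label{e:eigen}
\Delta_g\varphi_n+\lambda_n^2\varphi_n=0,\qquad \lambda_n\to\infty .
\end{equation}
The {\bf value distribution} $\Law(\varphi_n)$ is the law of $\varphi_n$, seen as a random variable on $(M,\vol)$. When the geodesic flow is chaotic, Berry \cite{Berry} predicted that eigenfunctions have Gaussian amplitudes and that their local autocorrelation is the Bessel function $J_0$. The first prediction was tested numerically by Hejhal and Rackner \cite{HR}. Its weakest version is the {\bf Gaussian distribution conjecture}: if $M$ is negatively curved and $\|\varphi_n\|_2=1$, then
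\begin{equation}\label{e:GDC}
\Law(\varphi_n)\longrightarrow\mathcal N(0,1)\quad\text{weakly}.
\end{equation}
See \cite[Introduction]{ABLM} and \cite{Humphries} for this and for stronger formulations.

\smallskip

In the same setting, the {\bf quantum unique ergodicity} (QUE) conjecture of Rudnick and Sarnak \cite{RS} asserts that the $\varphi_n$ equidistribute in phase space. It remains open, despite the results of \cite{Lin,Ana,DJ}. Several strong versions of Berry's prediction are known to imply equidistribution. Ab\'ert, Bergeron and Le Masson \cite{ABLM} obtain equidistribution on $M$ if the whole rescaled function around a random point converges in law to the Gaussian random wave; they also recall that the Gaussian moment conjecture implies QUE. Ingremeau \cite[Proposition 3]{Ing} obtains equidistribution in phase space from the analogous local convergence in Euclidean domains. If \eqref{e:GDC} is assumed separately on every subregion, then equidistribution on $M$ is immediate. By contrast, \eqref{e:GDC} itself concerns a single histogram. It does not record where the values are taken, it involves no pair of points, and it gives no bound on any moment beyond the second.

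\smallskip

A parallel question arises in the statistics of {\bf isotropic random fields} on $S^2$, where only one realization is observed. Marinucci and Peccati \cite{MP} call a field {\bf high-frequency Gaussian} (HFG) if its normalized component of degree $\ell$, evaluated at one point, is asymptotically normal. They call it {\bf high-frequency ergodic} (HFE) if its empirical power spectrum is consistent in mean square. They conjectured that the two properties are equivalent for Hermite transforms of Gaussian fields, and probably more generally, and they analysed the quadratic case. Campese, Marinucci and Rossi \cite{CMR} gave partial results in the direction from HFE to HFG, under regularity assumptions on the density of the harmonic coefficients.

\medskip

This paper shows that, in both settings, the one-point law already controls the distribution of mass. We prove the following.

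\begin{itemize}
\item[\bf (1)] If the curvature vanishes nowhere, every limit of value distributions with no loss of $L^2$ mass has fourth moment at least three times its squared second moment (Theorem \ref{t:kurt}).

\item[\bf (2)] Under the same assumption on the curvature, \eqref{e:GDC} implies QUE in phase space. It also implies Berry's second prediction, on the autocorrelation, in most balls of any radius $r_n\to0$ with $\lambda_nr_n\to\infty$ (Theorem \ref{t:que}).

\item[\bf (3)] For every isotropic field of finite variance on $S^2$, HFG implies that the empirical power spectrum is consistent. For polynomial transforms of Gaussian fields it implies HFE exactly as defined in \cite{MP} (Theorem \ref{t:MP}).
\end{itemize}

\begin{remark}\label{r:intro}
\begin{itemize}
\item[(i)] Point {\bf (1)} concerns the fourth moment \emph{of the limit}. By Fatou's lemma this is at most $\liminf\int\varphi_n^4$, so a lower bound on $\int\varphi_n^4$ would not imply it: the $L^4$ mass could sit on sets of vanishing area. For the moments themselves, see \cite{BK} on fourth moments of Hecke--Maass forms and \cite{WZ} on third moments on curved surfaces.

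\item[(ii)] The proof runs as follows. Near a typical point, $\varphi_n$ looks like a stationary random solution $u$ of the Helmholtz equation. The energy carried by each family of directions forms a divergence-free current. A div--curl lemma, which needs moments of the limit only, shows that the energies of transverse directions are uncorrelated. Curvature prevents any single direction from carrying positive mean energy. Pairs of transverse directions then contribute $2(\E u^2)^2$ to the variance of $u^2$.

\item[(iii)] Point {\bf (2)} is an implication between two open conjectures; we prove neither of them unconditionally. We also do not address the implication from HFE to HFG within the class of Hermite transforms.
\end{itemize}
\end{remark}

Precise statements are in Section \ref{s:results} and background material is in Section \ref{s:prelim}. Sections \ref{s:lemmas} and \ref{s:measures} contain the analytic and the geometric ingredients, which are combined in Sections \ref{s:main} and \ref{s:MP}.

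\section{Formal statement of the results}\label{s:results}

\subsection{Conventions}
The following is in force throughout.

\begin{assumption}\label{a:K}
$(M,g)$ is a smooth closed connected surface whose Gaussian curvature $K$ vanishes nowhere. Thus $K>0$ everywhere or $K<0$ everywhere.
\end{assumption}

All our statements descend from the orientation cover, so we take $M$ oriented. We identify the unit tangent and cotangent bundles, denote them by $SM$, and write $g_s$ for the geodesic flow and $X$ for its generator.

Every sequence \eqref{e:eigen} bounded in $L^2$ has a subsequence with a {\bf semiclassical measure} $\mu$. This is a finite $g_s$-invariant measure on $SM$ such that
$\langle \mathrm{Op}_{1/\lambda_n}(a)\varphi_n,\varphi_n\rangle\to\int a\,\dd\mu$ for all symbols $a$; see \cite[Chapters 5 and 15]{Zw}. The sequence {\bf satisfies QUE} if its only semiclassical measure is the Liouville probability measure.

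For a probability measure $\Lambda$ on $\R$, we set $m_p(\Lambda)=\int|t|^p\Lambda(\dd t)$. Let $\mathcal P_2$ be the set of those with $m_2<\infty$. We give it the Wasserstein topology, in which convergence means weak convergence together with convergence of $m_2$. If $\Law(\varphi_n)$ converges in $\mathcal P_2$, then $\{\varphi_n^2\}$ is uniformly integrable. Finally, $\sigma$ is the uniform probability measure on $S^1$, $|\nu|$ is the total mass of a measure $\nu$, and $a\wedge b=a_1b_2-a_2b_1$.

\subsection{Deterministic eigenfunctions}

\begin{theorem}[Kurtosis inequality]\label{t:kurt}
Let $\varphi_n$ satisfy \eqref{e:eigen}, and suppose that $\Law(\varphi_n)\to\Lambda$ in $\mathcal P_2$. Then
\begin{equation}\label{e:kurt}
m_4(\Lambda)\geq3\,m_2(\Lambda)^2 .
\end{equation}
If $m_2(\Lambda)=1$ and $m_4(\Lambda)=3$, the following two properties hold.
\begin{itemize}
\item[\bf (a)] The sequence $(\varphi_n)$ satisfies QUE.
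\item[\bf (b)] For every smooth vector field $Z$ and all radii $r_n\to0$ with $\lambda_nr_n\to\infty$,
\[
\int_M\left|\fint_{B(x,r_n)}\varphi_n(y)\,\varphi_n\!\left(\exp_y\frac{Z(y)}{\lambda_n}\right)\vol(\dd y)-J_0\big(\|Z(x)\|_g\big)\right|\vol(\dd x)\longrightarrow0 .
\]
\end{itemize}
\end{theorem}

With $Z=0$, property {\bf (b)} is equidistribution of the $L^2$ mass on most balls, down to the Planck scale. If $\|\varphi_n\|_2=1$, then \eqref{e:GDC} is convergence in $\mathcal P_2$ to a law with $m_2=1$ and $m_4=3$. The next statement is therefore a special case.

\begin{theorem}\label{t:que}
Every $L^2$-normalized sequence \eqref{e:eigen} satisfying \eqref{e:GDC} has properties {\bf (a)} and {\bf (b)}. In particular, on each closed negatively curved surface, the Gaussian distribution conjecture for a real orthonormal eigenbasis implies the quantum unique ergodicity conjecture for that basis.
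\end{theorem}

\begin{remark}
Some assumption on the geometry is needed in Theorem \ref{t:kurt}. On the square flat torus, the eigenfunctions $\sqrt2\cos(nx_1)$ have $m_2=1$ and $m_4=3/2$.
\end{remark}

\subsection{Isotropic random fields}
Let $T$ be a real, centered, jointly measurable random field on $S^2$, with finite variance and rotation-invariant law. Let $T_\ell=\sum_ma_{\ell m}Y_{\ell m}$ be its component of degree $\ell$, and put
\[
C_\ell=\E|a_{\ell m}|^2,\qquad \widehat C_\ell=\frac1{2\ell+1}\sum_{m=-\ell}^{\ell}|a_{\ell m}|^2 .
\]
Limits are taken along degrees with $C_\ell>0$. We set
\[
\widetilde T_\ell=\frac{T_\ell}{\sqrt{\Var\,T_\ell(x)}},\qquad
\widetilde C_\ell=\frac{\widehat C_\ell}{C_\ell}=\int_{S^2}\widetilde T_\ell^{\,2}\,\dd\vol .
\]

\begin{definition}[See \cite{MP}]
The field $T$ is HFG if $\widetilde T_\ell(x)$ converges in law to $\mathcal N(0,1)$ for one, hence every, $x\in S^2$. It is HFE if $\E(\widetilde C_\ell-1)^2\to0$.
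\end{definition}

\begin{theorem}\label{t:MP}
If $T$ is HFG, then for every Borel set $A\subset S^2$
\begin{equation}\label{e:mask}
\E\left|\int_A\widetilde T_\ell^{\,2}\,\dd\vol-\vol(A)\right|\longrightarrow0 .
\end{equation}
In particular $\E|\widetilde C_\ell-1|\to0$, and $T$ is HFE as soon as $\{\widetilde C_\ell^{\,2}\}$ is uniformly integrable. This last condition holds whenever $T$ is a polynomial transform of a Gaussian field.
\end{theorem}

\begin{remark}
Two examples show that the statement cannot be improved for general fields. In both, $T=\sum_{\ell\ge2}2^{-\ell}\widetilde T_\ell$ has independent components.
\begin{itemize}
\item[(i)] \emph{HFE does not imply HFG.} Let $\widetilde T_\ell$ be a uniformly rotated copy of the $L^2$-normalized harmonic $c_\ell\,\mathrm{Re}(x_1+ix_2)^\ell$. Then $\widetilde C_\ell=1$, while $\widetilde T_\ell(x)\to0$ in probability.
\item[(ii)] \emph{Mean-square convergence needs an integrability condition.} Multiply a unit-variance Gaussian harmonic by an independent $\xi_\ell>0$, where $\xi_\ell^2=\ell$ with probability $\ell^{-2}$ and $\xi_\ell^2=\ell/(\ell+1)$ otherwise. The resulting field is HFG, but $\E(\widetilde C_\ell-1)^2\ge\Var(\xi_\ell^2)\to1$.
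\end{itemize}
\end{remark}

\section{Preliminary notions}\label{s:prelim}

\subsection{Stationary waves}\label{ss:waves}
A {\bf stationary wave} is a random element $u$ of $C^\infty(\R^2;\R)$, with translation-invariant law, such that $\Delta u+u=0$ and $\E u(0)^4<\infty$. It need not be Gaussian or ergodic. By interior elliptic estimates and the Borel--Cantelli lemma, all derivatives of $u$ have finite fourth moments and a.s. grow at most polynomially. Inside an expectation, fields are evaluated at $0$ unless a point is indicated.

Let $\Inv$ be the $\sigma$-field of translation-invariant events. Bochner's theorem, applied to the ergodic components, gives an $\Inv$-measurable even measure $\nu$ on $S^1$ such that
\[
\E[u(z)u(0)\,|\,\Inv]=\int_{S^1}e^{i\langle z,\theta\rangle}\nu(\dd\theta).
\]
We write $\nub=\E\nu$. For $f\in C^\infty(S^1)$, let $u_f$ be the image of $u$ under a Fourier multiplier in $C_c^\infty(\R^2)$ extending $f$. The choice of extension is irrelevant, because $(|\xi|^2-1)\hat u=0$. We have $u_f(0)\in L^4$ and
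\begin{equation}\label{e:cov}
\E[u_f\overline{u_h}\,|\,\Inv]=\nu(f\bar h).
\end{equation}

By Stone's theorem, translations act on the square-integrable functionals of $u$ as $\int e^{i\langle z,\xi\rangle}\Pi(\dd\xi)$. Here $\Pi$ is a projection-valued measure, and $\Pi(\{0\})=\E[\,\cdot\,|\,\Inv]$.

We say that a square-integrable field $F(z)=F_0(u(\cdot+z))$ has {\bf spectrum in} a compact set $S$ if its paths are a.s. tempered with Fourier transform supported in $S$. In that case $F(0)$ lies in the range of $\Pi(S)$, since $F*\psi=0$ for every Schwartz function $\psi$ with $\hat\psi$ supported off $S$. Hence, if $F$ and $G$ have spectra in $S$ and $S'$,
\begin{equation}\label{e:spec}
\E[F\overline G]=
\begin{cases}
0&\text{if }S\cap S'=\emptyset,\\
\E\big[\E[F|\Inv]\,\overline{\E[G|\Inv]}\big]&\text{if }S\cap S'\subset\{0\}.
\end{cases}
\end{equation}
The field $u_f$ has spectrum in $\operatorname{supp}f$. Spectra add under products and change sign under conjugation.

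\subsection{Young measures and truncation}\label{ss:young}
Let $U\subset\R^2$ be a disc, and let $v_n$ be measurable maps from $U$ to a Polish space. They {\bf generate the Young measure} $(\pi_x)_{x\in U}$ if the image of Lebesgue measure under $x\mapsto(x,v_n(x))$ converges weakly to $\dd x\,\pi_x(\dd v)$. By Prokhorov's theorem, every tight sequence has such a subsequence. The convergence extends to a continuous unbounded test function $\Gamma$ whenever the functions $\Gamma(x,v_n(x))$ are uniformly integrable.

We will use the classical {\bf Lipschitz truncation} \cite{AF}. Let $\Phi\in W^{1,1}(\R^2;\R^2)$ and $L>0$, and let $E$ be the set where the maximal function of $|\nabla\Phi|$ exceeds $L$. Then
\begin{equation}\label{e:weak}
|E|\le\frac CL\int_{\{|\nabla\Phi|\ge L/2\}}|\nabla\Phi| .
\end{equation}
Moreover, there is a $CL$-Lipschitz map $\Psi$ such that $\Psi=\Phi$, $\nabla\Psi=\nabla\Phi$ and $|\nabla\Phi|\le L$ a.e. outside $E$. The constant $C$ is absolute.

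\subsection{Densities and tangents}\label{ss:gmt}
For a finite Borel measure $\mm$ on $\R^2$, put
\[
\Theta^*(z)=\limsup_{r\to0}\frac{\mm(B(z,r))}{2r}.
\]
We say that $\mm$ has a {\bf tangent line} $\R e$ at $z$ if $r^{-1}\mm(z+r\,\cdot)$ converges vaguely to a positive multiple of $\Haus^1|_{\R e}$ as $r\to0$. We need three standard facts.
\begin{itemize}
\item[\bf (G1)] On a Borel set where $\Theta^*$ lies between two positive constants, $\mm$ and $\Haus^1$ are comparable \cite[Theorem 6.9]{Mat}.
\item[\bf (G2)] A Borel set of finite $\Haus^1$ measure is the union of a rectifiable set and a purely unrectifiable set $E$. For every non-empty open double cone $V$ with vertex $0$,
\[
\limsup_{r\to0}r^{-1}\Haus^1\big(E\cap(z+V)\cap B(z,r)\big)>0
\]
at $\Haus^1$-a.e. $z\in E$ \cite[Theorem 15.6 and Corollary 15.16]{Mat}.
\item[\bf (G3)] If $E$ is rectifiable and $\mm|_E\ll\Haus^1$, then $\mm$ has a tangent line at $\mm$-a.e. point of $E$. This is \cite[Theorem 2.83]{AFP}, combined with the Besicovitch density theorem.
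\end{itemize}

\section{Transverse directions: three lemmas}\label{s:lemmas}

We call a stationary wave {\bf decorrelated} if
\begin{equation}\label{e:decor}
\E[\nu\otimes\nu]=\nub\otimes\nub\quad\text{on }\{(\theta,\theta'):\theta'\neq\pm\theta\}.
\end{equation}

\subsection{A lower bound for the fourth moment}
The first lemma rests on the property of the circle used by Zygmund \cite{Zyg} for toral eigenfunctions: for points of $S^1$,
\begin{equation}\label{e:B2}
\theta_1+\theta_2=\theta_3+\theta_4\neq0\quad\Longrightarrow\quad\{\theta_1,\theta_2\}=\{\theta_3,\theta_4\}.
\end{equation}

\begin{lemma}\label{l:bessel}
If $u$ is a decorrelated stationary wave and $\nub$ has no atoms, then
\[
\E u^4\ge3|\nub|^2+\Var|\nu| .
\]
\end{lemma}

\begin{proof}
Cut $S^1$ into $2N$ congruent open arcs $I_a$, with $N\ge2$. The antipodal map permutes these arcs. Choose $\chi_a\in C_c^\infty(I_a;[0,1])$, with support $S_a$, and choose $\chi_a'\in C_c^\infty(I_a)$ equal to $1$ near $S_a$. Let $\mathcal T$ be the set of unordered pairs $\{a,b\}$ with $I_b\ne\pm I_a$.

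Fix $\{a,b\}\in\mathcal T$. By \eqref{e:B2}, the difference sets $I_a-I_a$ and $I_b-I_b$ meet only at $0$. So, for $f,f'\in C^\infty_c(I_a)$ and $h,h'\in C_c^\infty(I_b)$, relations \eqref{e:spec}, \eqref{e:cov} and \eqref{e:decor} give
\begin{equation}\label{e:factor}
\E\big[u_f\overline{u_{f'}}\,u_h\overline{u_{h'}}\big]
=\E\big[\nu(f\overline{f'})\,\nu(h\overline{h'})\big]
=\nub(f\overline{f'})\,\nub(h\overline{h'}).
\end{equation}

Put $F_{ab}=u_{\chi_a}u_{\chi_b}$. The sets $S_a+S_b$, for $\{a,b\}\in\mathcal T$, avoid $0$ and are pairwise disjoint by \eqref{e:B2}. Thus the $F_{ab}$ are orthogonal to each other and to all $\Inv$-measurable variables. By \eqref{e:factor},
\[
\E|F_{ab}|^2=\nub(\chi_a^2)\,\nub(\chi_b^2)\le\nub(\chi_a)\,\nub(\chi_b).
\]
Now write $u=u_{\chi_a'}+u_{\chi_b'}+v$, where the spectrum of $v$ avoids $S_a\cup S_b$, and expand $u^2$. By \eqref{e:B2}, the only term whose spectrum can meet $S_a+S_b$ is $2u_{\chi_a'}u_{\chi_b'}$. Therefore
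\[
\E[u^2\overline{F_{ab}}]=2\,\nub(\chi_a)\,\nub(\chi_b).
\]
Since $\E[u^2|\Inv]=|\nu|$, Bessel's inequality yields
\[
\E u^4\ge\E|\nu|^2+4\sum_{\{a,b\}\in\mathcal T}\nub(\chi_a)\,\nub(\chi_b).
\]
Let $\chi_a$ increase to $\mathbf 1_{I_a}$. As $\nub$ is even and has no atoms, the last term tends to $2|\nub|^2-4\sum_a\nub(I_a)^2$. This in turn tends to $2|\nub|^2$ as $N\to\infty$. Finally, $\E|\nu|^2=|\nub|^2+\Var|\nu|$.
\end{proof}

\subsection{Currents}
For a multi-index $\alpha$, define the {\bf current}
\begin{equation}\label{e:current}
\jj_\alpha=u\,\nabla\partial^\alpha u-\partial^\alpha u\,\nabla u .
\end{equation}
It is divergence-free, because $u$ and $\partial^\alpha u$ solve the same Helmholtz equation. The computation below is a wave analogue of Davidson's second-order analysis of stationary line processes \cite{Dav}.

\begin{lemma}\label{l:currents}
A stationary wave is decorrelated provided that
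\begin{equation}\label{e:wedge}
\E[\jj_\alpha\wedge\jj_\beta]=\E[\jj_\alpha]\wedge\E[\jj_\beta]\quad\text{for all }\alpha,\beta .
\end{equation}
\end{lemma}

\begin{proof}
Consider the compactly supported complex measures
$q_{kl}(\dd\xi)=\langle\Pi(\dd\xi)\jj_\alpha^k,\jj_\beta^l\rangle$, where $k,l\in\{1,2\}$ label components. Both currents are divergence-free, so $\sum_k\xi_kq_{kl}=0$ and $\sum_l\xi_lq_{kl}=0$. A $2\times2$ matrix annihilated on both sides by a real vector $\xi\ne0$ is a multiple of $\xi^\perp\otimes\xi^\perp$, hence symmetric. Thus $q_{12}-q_{21}$ is carried by $\{0\}$, which means that
\[
\E[\jj_\alpha\wedge\jj_\beta]=\E\big[\E[\jj_\alpha|\Inv]\wedge\E[\jj_\beta|\Inv]\big].
\]
By \eqref{e:cov}, $\E[\jj_\alpha|\Inv]=2i\int\theta\,(i\theta)^\alpha\,\nu(\dd\theta)$. Hence \eqref{e:wedge} says that the signed measure
\[
(\theta\wedge\theta')\,\big(\E[\nu\otimes\nu]-\nub\otimes\nub\big)
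\]
annihilates all monomials $\theta^\alpha\theta'^\beta$. It is therefore zero, and \eqref{e:decor} follows.
\end{proof}

\subsection{A div--curl lemma with moments in the limit only}
Identity \eqref{e:wedge} has the form of the Murat--Tartar div--curl lemma \cite{Tar}. That lemma requires currents bounded in $L^2$, which for us would mean an $L^4$ bound on $\varphi_n$. The version of Conti, Dolzmann and M\"uller \cite{CDM} requires a uniformly integrable product. We have neither. What we need is an instance of the principle, developed by Kristensen \cite{Kri}, that a gradient Young measure with a finite $p$th moment behaves like one generated in $W^{1,p}$. We give a direct proof by truncation.

\begin{lemma}\label{l:divcurl}
Let $U$ be a disc, and let $A_n,B_n\in C^\infty(\overline U;\R^2)$ be uniformly integrable, with $\dive A_n$ and $\dive B_n$ bounded in $L^1(U)$. Suppose that $(A_n,B_n)$ generates a Young measure $(\pi_x)$ with
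\[
\int_U\int\big(|a|^2+|b|^2\big)\,\pi_x(\dd a,\dd b)\,\dd x<\infty .
\]
Let $(A(x),B(x))$ be the mean of $\pi_x$. Then $\int a\wedge b\,\dd\pi_x=A(x)\wedge B(x)$ for a.e. $x$.
\end{lemma}

\begin{proof}
We may pass to subsequences freely.

\smallskip
\emph{Step 1: reduction to gradients.} Let $Q_n$ be the convolution of $\mathbf 1_U\dive A_n$ with the locally integrable kernel $x/(2\pi|x|^2)$. Then $\dive Q_n=\dive A_n$ in $U$. By the Kolmogorov--Riesz criterion we may assume that $Q_n\to Q$ in $L^1(U)$.

Uniform integrability gives $A_n\rightharpoonup A$ weakly in $L^1$. So the fields $(A_n-Q_n)-(A-Q)$ are divergence-free and tend weakly to $0$. They equal $\nabla^\perp h_n$ for some $h_n\in W^{1,1}(U)$ of mean zero, and $h_n\to0$ in $L^1$ by Rellich's theorem. Define $h_n'$ from $B_n$ in the same way.

Fix $\zeta\in C_c^\infty(U)$ and put $\Phi_n=\zeta\cdot(h_n,h_n')$, extended by zero. Then $\Phi_n\to0$ in $L^1$, and the gradients $\nabla\Phi_n$ are uniformly integrable. Up to an error tending to $0$ in $L^1$, their rows are $\zeta(A_n-A)$ and $\zeta(B_n-B)$, rotated by a right angle. They therefore generate a Young measure $(\gamma_x)$ on $2\times2$ matrices with
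\[
\int_U\int|F|^2\,\gamma_x(\dd F)\,\dd x<\infty,\qquad
\int\det F\,\gamma_x(\dd F)=\zeta^2\Big(\int a\wedge b\,\dd\pi_x-A\wedge B\Big).
\]
It suffices to show that the last quantity vanishes a.e.

\smallskip
\emph{Step 2: truncation.} Put $\varepsilon_L=\int_U\int_{\{|F|\ge L/2\}}|F|^2\,\gamma_x(\dd F)\,\dd x$, so that $\varepsilon_L\to0$ as $L\to\infty$. Let $E_n$ and $\Psi_n$ be obtained by truncating $\Phi_n$ at level $L$. The function $|F|\mathbf 1_{\{|F|\ge L/2\}}$ is upper semicontinuous. Hence \eqref{e:weak} and uniform integrability give
\begin{equation}\label{e:En}
\limsup_n|E_n|\le\frac CL\int_U\int_{\{|F|\ge L/2\}}|F|\,\gamma_x(\dd F)\,\dd x\le\frac{C\varepsilon_L}{L^2}.
\end{equation}
Take $L$ so large that the right-hand side is less than $|U|/2$. Since $\Phi_n\to0$ in measure, the $CL$-Lipschitz maps $\Psi_n$ are then bounded on $U$. We may assume that they converge uniformly to some $\Psi$.

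By \eqref{e:En}, the set $\{\Psi\ne0\}$ has measure at most $C\varepsilon_L/L^2$. As $\nabla\Psi=0$ a.e. on $\{\Psi=0\}$, we get $\int_U|\det\nabla\Psi|\le C\varepsilon_L$. The Jacobian is weak-$*$ continuous on $W^{1,\infty}$. So, for $\psi\in C_c(U)$ with $|\psi|\le1$,
\[
\limsup_n\Big|\int_U\psi\det\nabla\Psi_n\Big|\le C\varepsilon_L .
\]
Let $\beta_L$ be a continuous function with values in $[0,1]$, equal to $1$ on $\{|F|\le L\}$ and to $0$ on $\{|F|\ge2L\}$. The functions $\beta_L(\nabla\Phi_n)\det\nabla\Phi_n$ and $\det\nabla\Psi_n$ agree a.e. outside $E_n$, and both are $O(L^2)$. Using \eqref{e:En} once more, we obtain
\[
\Big|\int_U\psi(x)\int\beta_L(F)\det F\,\gamma_x(\dd F)\,\dd x\Big|\le C\varepsilon_L .
\]
Letting $L\to\infty$, we conclude by dominated convergence.
\end{proof}

\section{Invariant measures and their projections}\label{s:measures}

\subsection{Square-integrable projections}
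Ledrappier and Lindenstrauss \cite{LL} showed that the projection to $M$ of an invariant measure can be studied through a transversal family of planar projections. Hovila, J\"arvenp\"a\"a, J\"arvenp\"a\"a and Ledrappier \cite{HJJL} brought rectifiability into this picture. We use both ideas.

\begin{proposition}\label{p:atoms}
Let $\mu=\nub_x(\dd\theta)\,\vol(\dd x)$ be a finite $g_s$-invariant measure on $SM$ such that $x\mapsto|\nub_x|$ belongs to $L^2(M)$. Then $\nub_x$ has no atoms for a.e. $x$.
\end{proposition}

\begin{proof}
\emph{Step 1: flow boxes and crossings.} Near a given geodesic, take Fermi coordinates $(t,y)$. Nearby geodesics are graphs of the solutions $y_z(t)$, $|t|<2\tau$, of a smooth second-order equation. They are indexed by $z=(y(0),y'(0))$ in a small disc. The pairs $(t,z)$ are coordinates on an open subset of $SM$, which we call a box. By invariance, on this box
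\begin{equation}\label{e:box}
\mu=c(t,z)\,\dd t\,\mm(\dd z),
\end{equation}
where $\mm$ is a finite measure and $c$ is smooth and bounded between positive constants.

For two parameters $z,z'$, write $\delta=y_z-y_{z'}$. Then $|\delta''|\le C(|\delta|+|\delta'|)$. By Gronwall's lemma we can choose $\tau\le1$ so small that, for $|t|,|t'|<2\tau$,
\begin{equation}\label{e:transv}
\tfrac12|z-z'|\le|(\delta(t),\delta'(t))|\le2|z-z'|,\qquad
|\delta'(t)-\delta'(t')|\le\tfrac18|z-z'| .
\end{equation}
We fix finitely many boxes whose middle parts $\{|t|<\tau\}$ cover $SM$.

Let $\mathcal C_z$ be the set of $z'$ such that $|\delta(t_0)|<\frac\tau8|z-z'|$ for some $|t_0|\le\tau$. If $z'\in\mathcal C_z$, then \eqref{e:transv} shows that $|\delta'|\ge\frac14|z-z'|$ throughout, so $\delta$ has a zero within $\tau/2$ of $t_0$. Consequently the quantity
\[
N_r(z,z')=r^{-1}\big|\{|t|<2\tau:|\delta(t)|\le r\}\big|
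\]
satisfies
\begin{equation}\label{e:Nr}
N_r(z,z')\le\frac8{|z-z'|},\qquad\liminf_{r\to0}N_r(z,z')\ge\frac1{|z-z'|}\qquad(z'\in\mathcal C_z).
\end{equation}

By hypothesis, the image of $\dd t\,\mm(\dd z)$ under $(t,z)\mapsto(t,y_z(t))$ has a density $p\in L^2$. Hence
\[
\iint N_r\,\dd\mm\,\dd\mm=\frac1r\iiint_{\{|y-y'|\le r\}}p(t,y)\,p(t,y')\,\dd y\,\dd y'\,\dd t\le2\|p\|_2^2 .
\]
By Fatou's lemma and \eqref{e:Nr}, for $\mm$-a.e. $z$,
\begin{equation}\label{e:energy}
\int_{\mathcal C_z}\frac{\mm(\dd z')}{|z-z'|}<\infty,\qquad\text{and so}\qquad
\mm\big(\mathcal C_z\cap B(z,r)\big)=o(r).
\end{equation}
Moreover, for a.e. fixed $t$ we have $\mm(B(z,r))\le\int_{|y-y_z(t)|\le2r}p(t,y)\,\dd y$. Lebesgue's differentiation theorem then gives $\Theta^*<\infty$ $\mm$-a.e.

\smallskip
\emph{Step 2: points of positive density have tangents.} On $E_j=\{1/j<\Theta^*<j\}$, the measures $\mm$ and $\Haus^1$ are comparable by {\bf (G1)}. Taking $t_0=0$, we see that $\mathcal C_z$ contains all parameters $z'$ in the cone $\{|z_1'-z_1|<\frac\tau8|z'-z|\}$. By \eqref{e:energy} and {\bf (G2)}, the purely unrectifiable part of $E_j$ is null. By {\bf (G3)}, $\mm$ has a tangent line at $\mm$-a.e. point of $\{\Theta^*>0\}$.

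Suppose that \eqref{e:energy} holds at $z$ and that $\R e$ is a tangent line there. We claim that
\begin{equation}\label{e:nozero}
\partial_zy_z(t)\cdot e\ne0\qquad\text{for all }|t|\le\tau .
\end{equation}
Otherwise $\mathcal C_z$ would contain the intersection of a small ball around $z$ with an open cone around $z+\R e$. The part of this cone inside $B(z,r)$ has mass at least a constant times $r$, which contradicts \eqref{e:energy}.

\smallskip
\emph{Step 3: curvature excludes tangents.} Give $SM$ the Sasaki metric. Let $\mathcal R$ be the Borel set of points $\xi\in SM$ at which the blow-ups of $\mu$ at scale $r$, divided by $r^2$, converge vaguely to $\vartheta(\xi)\Haus^2|_{P(\xi)}$. Here $P(\xi)\subset T_\xi SM$ is a plane and $0<\vartheta(\xi)<\infty$. Each $g_s$ is a diffeomorphism preserving $\mu$. Hence $\mathcal R$ is invariant, and
\begin{equation}\label{e:cocycle}
P(g_s\xi)=\dd g_s\,P(\xi),\qquad
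\vartheta(g_s\xi)\,\mathrm{Jac}\big(\dd g_s|_{P(\xi)}\big)=\vartheta(\xi).
\end{equation}

By \eqref{e:box}, a point $(t,z)$ belongs to $\mathcal R$ exactly when $\mm$ has a tangent line $\R e$ at $z$, and then $P$ is spanned by $\partial_t$ and $e$. In particular $X\in P$. Along the orbit of $\xi\in\mathcal R$, the plane $P$ is therefore spanned by $X$ and by the vector $(Y,Y')$ associated with a non-trivial normal Jacobi field, $Y''+KY=0$. The Jacobian in \eqref{e:cocycle} equals $|(Y,Y')(s)|/|(Y,Y')(0)|$.

Inside a box, the zeros of $Y$ are those of $\partial_zy_z(t)\cdot e$. The middle parts of the boxes cover $SM$. So \eqref{e:nozero} provides $\varepsilon>0$ such that $Y$ has no zero in $[-\varepsilon,\varepsilon]$ for $\mu$-a.e. $\xi\in\mathcal R$. By invariance, for $\mu$-a.e. $\xi\in\mathcal R$ the field $Y$ has no zero on $\R$.

If $K>0$, Sturm's comparison theorem excludes such a field. If $K<0$, then $|Y|$ is strictly convex, so it tends to infinity in at least one time direction. By \eqref{e:cocycle}, $\vartheta(g_s\xi)\to0$ in that direction. Poincar\'e recurrence, applied to $g_{1}$, $g_{-1}$ and the sets $\{\vartheta>1/j\}$, shows that such points form a null set. In both cases $\mu(\mathcal R)=0$. By Step 2, we conclude that $\Theta^*=0$ $\mm$-a.e. in every box.

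\smallskip
\emph{Step 4: absence of atoms.} Disintegrate $\dd t\,\mm(\dd z)=\mm_{t,y}(\dd z)\,\dd t\,\dd y$ over the map $(t,z)\mapsto(t,y_z(t))$, and put $a(t,z)=\mm_{t,y_z(t)}(\{z\})$. In view of \eqref{e:box}, it suffices to show that $a(t,z)=0$ for $\dd t\,\mm$-a.e. $(t,z)$ with $|t|<\tau$.

Let $O$ belong to a countable base of open discs. For a.e. $(t,y)$,
\[
\mm_{t,y}(O)=\lim_{r\to0}\frac1{2r}\,\mm\{z'\in O:|y_{z'}(t)-y|\le r\}.
\]
By absolute continuity, this holds at $y=y_z(t)$ for $\dd t\,\mm$-a.e. $(t,z)$. Note also that if $z'\notin\mathcal C_z$ and $|\delta(t)|\le r$ for some $|t|\le\tau$, then $|z-z'|\le8r/\tau$. Fatou's lemma and \eqref{e:Nr} thus give, for $\mm$-a.e. $z$ and every $O\ni z$ in the base,
\[
\int_{-\tau}^{\tau}a(t,z)\,\dd t\le
\limsup_{r\to0}\frac\tau r\,\mm\big(\overline B(z,8r/\tau)\big)
+4\int_{O\cap\mathcal C_z}\frac{\mm(\dd z')}{|z-z'|}.
\]
The first term vanishes by Step 3. By \eqref{e:energy}, the second tends to $0$ as $O$ shrinks to $z$, since $z\notin\mathcal C_z$.
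\end{proof}

\subsection{Uniform projections}
Invariant measures with uniform projection are studied by Han \cite{Han}, using fibrewise Fourier analysis and holomorphic functions on the transport twistor space. The next statement belongs to that circle of ideas and we claim no novelty for it. We include a short proof of the case we need.

\begin{proposition}\label{p:liouville}
Let $\mu=\nub_x(\dd\theta)\,\vol(\dd x)$ be $g_s$-invariant, where the $\nub_x$ are even probability measures. Then $\mu$ is the Liouville measure.
\end{proposition}

\begin{proof}
Parametrize the fibres by an angle $\theta$, and let $\Omega_k$ be the space of smooth functions on $SM$ that are proportional to $e^{ik\theta}$ on each fibre. Following Guillemin and Kazhdan \cite{GK}, write $X=\eta_++\eta_-$, where the complex vector fields $\eta_\pm$ map $\Omega_k$ to $\Omega_{k\pm1}$. For $k\ge0$, the operator $\eta_-$ on $\Omega_k$ is the $\bar\partial$ operator on the $k$th power of the canonical bundle. It is thus elliptic, and its kernel consists of the holomorphic $k$-differentials.

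The Fourier modes of $\mu$ are the bounded functions
\[
w_k(x,\theta)=\int e^{ik(\theta-\theta')}\,\nub_x(\dd\theta').
\]
By hypothesis $w_0=1$ and $w_1=0$, and invariance means that
\begin{equation}\label{e:ladder}
\eta_+w_{k-1}+\eta_-w_{k+1}=0\qquad(k\in\mathbb Z).
\end{equation}
By induction and ellipticity, $w_k\in\Omega_k$ for all $k\ge0$. We must show that $w_k=0$ for $k\ge1$.

If $K>0$, then $M$ is a sphere and carries no non-zero holomorphic $k$-differential with $k\ge1$. The claim follows from \eqref{e:ladder} by induction.

Let $K<0$, and consider the power series $h=\sum_{k\ge0}w_k\zeta^k$. The operator $\mathcal D=\zeta\eta_++\zeta^{-1}\eta_-$ is a derivation on formal Laurent series with smooth coefficients. We have $\mathcal Dh=0$, by \eqref{e:ladder} and the values of $w_0$ and $w_1$. Hence
\[
f=1-1/h=\sum_{k\ge1}f_k\zeta^k
\]
also satisfies $\mathcal Df=0$, and $f_k\in\Omega_k$.

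For $|\zeta|<1$, the sum $h=\int(1-\zeta e^{i(\theta-\theta')})^{-1}\nub_x(\dd\theta')$ has real part larger than $1/2$, so $|f|<1$. It follows that $\sum_k|f_k|^2\le1$ a.e. The orthogonal series $F=\sum_{k\ge1}f_k$ therefore converges in $L^2(SM)$, and $\mathcal Df=0$ says that $XF=0$. The geodesic flow is ergodic in negative curvature, so $F$ is constant. Thus every $f_k$ vanishes, and $h=1$.
\end{proof}

\section{Proof of Theorem \ref{t:kurt}}\label{s:main}

We may assume that $m_4(\Lambda)<\infty$. It is enough to show that every subsequence has a further subsequence along which the conclusions hold. In particular, we may assume that $(\varphi_n)$ has a semiclassical measure $\mu$.

\subsection{Local limits}
We use the local weak limits of \cite{Ing,ABLM}, keeping track of the base point. Cover $M$ by finitely many coordinate discs $U$, each relatively compact in an isothermal chart. In such a chart $g=\kappa(x)^2|\dd x|^2$ and
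\[
\Delta\varphi_n+\lambda_n^2\kappa^2\varphi_n=0 .
\]
Let $\chi$ be a cutoff supported in the chart and equal to $1$ near $\overline U$. Define
\[
u_n^x(z)=(\chi\varphi_n)(x+z/\lambda_n),\qquad x\in U,\ z\in\R^2 .
\]
For fixed $j$ and $R$, and for large $n$, interior elliptic estimates give
\begin{equation}\label{e:elliptic}
\|u_n^x\|^2_{C^j(B(0,R))}\le C_{j,R}\int_{B(0,R+1)}(\chi\varphi_n)^2(x+z/\lambda_n)\,\dd z .
\end{equation}
Up to a constant, the right-hand side is an average of translates of the uniformly integrable functions $(\chi\varphi_n)^2$. So both sides are uniformly integrable in $x$.

Along a subsequence, the maps $x\mapsto u_n^x\in C^\infty(\R^2)$ therefore generate a Young measure $(\PP_x)$. Writing $\E_x$ for the corresponding expectation, we have
\begin{equation}\label{e:conv}
\int_U\Gamma(x,u_n^x)\,\vol(\dd x)\longrightarrow\int_U\E_x\Gamma(x,u)\,\vol(\dd x)
\end{equation}
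for every continuous $\Gamma$ with $|\Gamma(x,u)|\le C(1+\|u\|^2_{C^j(B(0,R))})$.

Since $u_n^x(\cdot+z)=u_n^{x+z/\lambda_n}$, the law $\PP_x$ is translation-invariant for a.e. $x$. It is carried by solutions of $\Delta u+\kappa(x)^2u=0$. Let $(\omega_U)$ be a partition of unity subordinate to the discs. For a quantity $q$ defined on each disc, we abbreviate $\sum_U\int\omega_U\,q\,\dd\vol$ to $\int_Mq\,\dd\vol$. Applying \eqref{e:conv} to $\omega_U(x)\min(u(0)^4,L)$ and letting $L\to\infty$, we find
\begin{equation}\label{e:m4}
\int_M\E_xu^4\,\dd\vol=m_4(\Lambda)<\infty .
\end{equation}

For a.e. $x$, the field $u(\cdot/\kappa(x))$ under $\PP_x$ is thus a stationary wave. Let $\nu$ be its random spectral measure, and put $\nub_x=\E_x\nu$ and $\rho(x)=|\nub_x|=\E_xu^2$. Identify $\theta\in S^1$ with the unit covector $\kappa(x)\theta$. For $b\in C_c^\infty(U)$, relation \eqref{e:conv} gives
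\[
\int b(x)\,\xi^\alpha\,\dd\mu=\lim_n\int b\,\varphi_n\,(-i\partial/\lambda_n)^\alpha\varphi_n\,\dd\vol
=\int b(x)\int(\kappa(x)\theta)^\alpha\,\nub_x(\dd\theta)\,\vol(\dd x).
\]
Hence $\mu=\nub_x(\dd\theta)\,\vol(\dd x)$, and $\int\rho\,\dd\vol=m_2(\Lambda)$. Since $\rho^2\le\E_xu^4$, relation \eqref{e:m4} shows that $\rho\in L^2(M)$. By Proposition \ref{p:atoms}, $\nub_x$ has no atoms for a.e. $x$.

\subsection{The inequality}
Fix multi-indices $\alpha$ and $\beta$. Let $A_n(x)$ and $B_n(x)$ be the currents $\jj_\alpha$ and $\jj_\beta$ of $u_n^x$, evaluated at $z=0$. With $\varphi_{n,\alpha}=(\partial/\lambda_n)^\alpha\varphi_n$, this means that
\[
A_n=\lambda_n^{-1}\big(\varphi_n\nabla\varphi_{n,\alpha}-\varphi_{n,\alpha}\nabla\varphi_n\big).
\]
We check the three hypotheses of Lemma \ref{l:divcurl}.

First, $A_n$ and $B_n$ are uniformly integrable by \eqref{e:elliptic}. Second,
\[
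\dive A_n=-\lambda_n\varphi_n\big[(\partial/\lambda_n)^\alpha(\kappa^2\varphi_n)-\kappa^2\varphi_{n,\alpha}\big].
\]
In each term of the Leibniz expansion of the bracket, at least one derivative falls on $\kappa^2$ and produces a factor $\lambda_n^{-1}$. So $\dive A_n$ is bounded in $L^1(U)$, and likewise $\dive B_n$. Third, the Young measure of $(A_n,B_n)$ is the law of $(\jj_\alpha(0),\jj_\beta(0))$ under $\PP_x$. By elliptic estimates and stationarity its second moment is at most $C\,\E_xu^4$. This is integrable on $U$, because the argument leading to \eqref{e:m4} also gives $\int_U\E_xu^4\,\dd\vol\le m_4(\Lambda)$.

Lemma \ref{l:divcurl} now yields \eqref{e:wedge} under $\PP_x$, for a.e. $x$ and all $\alpha,\beta$. Rescaling by $\kappa(x)$ only multiplies the currents by constants. By Lemma \ref{l:currents}, the wave at a.e. $x$ is decorrelated. Lemma \ref{l:bessel} and \eqref{e:m4} then give
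\begin{equation}\label{e:final}
m_4(\Lambda)\ge3\,m_2(\Lambda)^2+3\int_M\big(\rho-m_2(\Lambda)\big)^2\,\dd\vol+\int_M\Var_x|\nu|\,\dd\vol .
\end{equation}
This proves \eqref{e:kurt}.

\subsection{The case of equality}
Suppose that $m_2(\Lambda)=1$ and $m_4(\Lambda)=3$. By \eqref{e:final}, for a.e. $x$ we have $\rho(x)=1$, and $|\nu|=1$ holds $\PP_x$-a.s. The measures $\nub_x$ are even, so Proposition \ref{p:liouville} shows that $\mu$ is the Liouville measure. This proves {\bf (a)}.

\smallskip

We now know that $\nub_x=\sigma$. By \eqref{e:decor}, the probability measure $\E_x[\nu\otimes\nu]$ agrees with $\sigma\otimes\sigma$ on a set of full $\sigma\otimes\sigma$ measure, so the two are equal. Hence $\Var_x\nu(f)=0$ for every continuous $f$. In other words,
\begin{equation}\label{e:nusigma}
\nu=\sigma\quad\PP_x\text{-a.s., for a.e. }x .
\end{equation}

Let $\mathcal A_r$ be the operator of averaging over geodesic balls of radius $r$, and put
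\[
G_n(y)=\varphi_n(y)\,\varphi_n\big(\exp_y(Z(y)/\lambda_n)\big)-J_0\big(\|Z(y)\|_g\big).
\]
These functions are bounded in $L^1$. Since $J_0(\|Z\|_g)$ is continuous and $r_n\to0$, property {\bf (b)} amounts to $\|\mathcal A_{r_n}G_n\|_1\to0$.

Fix $R>0$. For $x\in U$ and a suitable $R'$,
\[
\mathcal A_{R/\lambda_n}G_n(x)=\Gamma_R(x,u_n^x)+O\Big(\lambda_n^{-1}\big(1+\|u_n^x\|^2_{C^1(B(0,R'))}\big)\Big),
\]
where
\[
\Gamma_R(x,u)=\fint_{|z|<R/\kappa(x)}u(z)\,u(z+Z(x))\,\dd z-J_0\big(\kappa(x)|Z(x)|\big).
\]
The Fourier transform of $\sigma$ is $J_0(|\cdot|)$. So \eqref{e:nusigma} and the mean ergodic theorem give $\E_x|\Gamma_R|\to0$ as $R\to\infty$. Also $\E_x|\Gamma_R|\le2$. By \eqref{e:conv} and dominated convergence,
\begin{equation}\label{e:planck}
\lim_{R\to\infty}\limsup_{n\to\infty}\|\mathcal A_{R/\lambda_n}G_n\|_1=0 .
\end{equation}

To pass to the radius $r_n$, set $s_n=R/\lambda_n=o(r_n)$. Where $\mathrm{dist}(x,y)<r_n-s_n$, the kernel of $\mathcal A_{r_n}\mathcal A_{s_n}$ is $1+o(1)$ times that of $\mathcal A_{r_n}$, uniformly. It vanishes where $\mathrm{dist}(x,y)>r_n+s_n$, and it is $O(r_n^{-2})$ in between. Hence $\mathcal A_{r_n}\mathcal A_{s_n}-\mathcal A_{r_n}$ tends to $0$ in operator norm on $L^1$. The $\mathcal A_{r_n}$ are uniformly bounded on $L^1$, so
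\[
\limsup_n\|\mathcal A_{r_n}G_n\|_1\le C\limsup_n\|\mathcal A_{R/\lambda_n}G_n\|_1 .
\]
Together with \eqref{e:planck}, this proves {\bf (b)}. \qed

\section{Proof of Theorem \ref{t:MP}}\label{s:MP}

Fix a Borel set $A$. Let $\mathcal L_N\subset\mathcal P_2\times\R$ be the closure of the set of pairs
\[
\Big(\Law(\varphi),\int_A\varphi^2\,\dd\vol\Big),
\]
where $\varphi$ ranges over real spherical harmonics of degree at least $N$. Put $\mathcal L=\bigcap_N\mathcal L_N$. Each $(\Lambda,s)\in\mathcal L$ is a limit along harmonics $\varphi_n$ whose degrees diverge. By Theorem \ref{t:kurt},
\begin{equation}\label{e:L}
m_4(\Lambda)\ge3m_2(\Lambda)^2,\qquad\text{and}\qquad
s=\vol(A)\ \text{ if }\ m_2(\Lambda)=1,\ m_4(\Lambda)=3 .
\end{equation}
For the second assertion, note that {\bf (a)} gives $\varphi_n^2\,\vol\to\vol$ weakly. Uniform integrability of $\{\varphi_n^2\}$ extends this convergence to Borel sets.

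Let $\Lambda_\ell$ be the value distribution of the realization $\widetilde T_\ell$, a random element of $\mathcal P_2$. Let $s_\ell=\int_A\widetilde T_\ell^{\,2}\,\dd\vol$. By isotropy, $\E s_\ell=\vol(A)$, and $\E\Lambda_\ell$ is the law of $\widetilde T_\ell(x)$ at a fixed point $x$. This law has variance one, so HFG implies that $\E\Lambda_\ell\to\mathcal N(0,1)$ in $\mathcal P_2$. We can therefore choose numbers $L_j$ with
\[
\sup_\ell\,\E\int_{|t|>L_j}t^2\,\Lambda_\ell(\dd t)\le4^{-j}.
\]
By Markov's inequality, with probability at least $1-2^{1-J}$ we have $\int_{|t|>L_j}t^2\,\Lambda_\ell(\dd t)\le2^{-j}$ for all $j\ge J$. These inequalities define a relatively compact subset of $\mathcal P_2$. Thus the pairs $(\Lambda_\ell,s_\ell)$ are tight.

Let $(\Lambda,s)$ be a limit in law along a subsequence. Each $\mathcal L_N$ is closed, so the portmanteau theorem gives $(\Lambda,s)\in\mathcal L$ a.s. Testing against bounded continuous functions shows that $\E\Lambda=\mathcal N(0,1)$. By \eqref{e:L} and Jensen's inequality,
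\[
3=\E\,m_4(\Lambda)\ge3\,\E\big[m_2(\Lambda)^2\big]\ge3\big(\E\,m_2(\Lambda)\big)^2=3 .
\]
Equality holds throughout, so a.s. $m_2(\Lambda)=1$ and $m_4(\Lambda)=3$. By \eqref{e:L} again, $s=\vol(A)$ a.s.

Hence $s_\ell\to\vol(A)$ in probability. Since $s_\ell\ge0$ and $\E s_\ell=\vol(A)$, the convergence also holds in $L^1$, which is \eqref{e:mask}. Taking $A=S^2$ gives $\E|\widetilde C_\ell-1|\to0$. If $\{\widetilde C_\ell^{\,2}\}$ is uniformly integrable, the convergence holds in $L^2$.

Finally, let $T$ be a polynomial of degree $q$ in a Gaussian field. Then $\widetilde T_\ell(x)$ has unit variance and lies in the sum of the Wiener chaoses of order at most $q$. By Jensen's inequality and hypercontractivity \cite[Theorem 5.10]{Jan}, $\E\widetilde C_\ell^{\,3}\le\E\widetilde T_\ell(x)^6\le C_q$. So $\{\widetilde C_\ell^{\,2}\}$ is uniformly integrable. \qed

\end{document}
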